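\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\tr}{tr}

\title{\bfseries Extremal Lattices for Gaussian Gabor Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the sharp frame bounds of Gaussian Gabor systems over lattices of a fixed density $\delta$. For every real $\delta>1$, the square lattice uniquely maximizes the lower bound and uniquely minimizes the upper bound among rectangular lattices. This settles the rectangular case of the Strohmer--Beaver conjecture. For every real $\delta\ge2$, the hexagonal lattice has the same two properties among all lattices. Earlier proofs required an integer density in the first case and an even integer density in the second. We write each frame bound as an extremum of theta series weighted by states of a rotation algebra, and compare these series in logarithmic length. For the upper bound on rectangular lattices, the extremal series is a positive mixture of theta functions, and the bound satisfies a logarithmic majorization inequality. The hexagonal case with $1<\delta<2$ is not resolved here.
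\end{abstract}

\section{Introduction}

Let $g(x)=2^{1/4}e^{-\pi x^2}$. For a lattice $\Lambda\subset\R^2$ with $\delta$ points per unit area, let $A(\Lambda)$ and $B(\Lambda)$ be the best constants in
\[
 A\|f\|_2^2\le\sum_{(u,\xi)\in\Lambda}\Bigl|\int_\R f(x)g(x-u)e^{-2\pi i\xi x}\,dx\Bigr|^2\le B\|f\|_2^2,
 \qquad f\in L^2(\R).
\]
The lower bound is positive exactly when $\delta>1$~\cite{Lyu,SW}. We fix $\delta$ and ask which shape of lattice gives the best bounds.

Strohmer and Beaver~\cite{SB} conjectured that the hexagonal lattice minimizes the condition number $B/A$. The companion conjecture, which goes back to Le Floch, Alard and Berrou~\cite{LAB}, is that the square lattice is optimal among rectangular lattices. The original computations concerned density $2$. See~\cite{Fau19} for the problem at general density.

At integer density the frame operator is unitarily equivalent to a multiplication operator, and its bounds are extreme values of explicit theta series. At other densities it is an operator of Harper type, and no general formula for the ends of its spectrum is available. The rectangular problem has a further difficulty: as $\delta\downarrow1$, the lower bounds of all lattices tend to zero~\cite{BGL}, so any comparison must be accurate to first order in $\delta-1$.

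Our use of convexity in logarithmic length parallels Zhang's comparison of spanning-tree counts in product grids~\cite{Zhang}. There a discrete heat trace is written as a positive mixture of theta functions. Convexity in logarithmic length passes through the mixture and orders shapes of equal volume. Here a theta series is weighted by an extremal state of the rotation algebra. We take that state at the symmetric lattice and keep it fixed while the lattice is deformed. Symmetry removes the first variation, and what remains is a sum of second differences in logarithmic length. Only a few inequalities for the moments of the state are needed, so the frame bounds never have to be computed.

\subsection{Our Contributions}

\begin{enumerate}
\item[(1)] \emph{Rectangular lattices at every density} (Theorem~\ref{thm:square}). For each $\delta>1$, the square lattice is the unique maximizer of $A$ and the unique minimizer of $B$ among rectangular lattices.
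\item[(2)] \emph{A majorization inequality} (Proposition~\ref{prop:major}). As a function of the aspect ratio, the upper bound satisfies $B(y)B(y')\le B(y+y')B(yy'/(y+y'))$ at every density. In particular, it is log-convex along dyadic aspect ratios.
\item[(3)] \emph{General lattices at density at least two} (Theorem~\ref{thm:hex}). For each $\delta\ge2$, the hexagonal lattice is the unique maximizer of $A$ and the unique minimizer of $B$ among all lattices.
\end{enumerate}

\subsection{Related Work}

\paragraph{Relation to earlier work.}
Janssen~\cite{Jan96} computed the bounds for rectangular lattices of integer density. Faulhuber and Steinerberger~\cite{FS} proved that the square is optimal in that setting. Their log-convexity theorem for the Jacobi theta function is also the one-dimensional input of~\cite{Zhang}. For general lattices of even integer density, Faulhuber~\cite{Fau18} deduced the statement about $B$ from Montgomery's theorem~\cite{Mon}, and B\'etermin, Faulhuber and Steinerberger~\cite{BFS} proved the statement about $A$. To our knowledge, neither conjecture had been proved at any noninteger density, and the hexagonal one was also open at odd densities. Our proofs do not use these optimality theorems. They also do not need the Hartman--Watson formula that supplies the mixture in~\cite{Zhang}.

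The link between Gabor frames and rotation algebras comes from Rieffel~\cite{Rie} and is developed for Gaussians by Luef and Manin~\cite{LM}. Lemma~\ref{lem:moments}(b) is an uncertainty relation for unitaries of the kind studied by Massar and Spindel~\cite{MS}. The shear in Proposition~\ref{prop:major} is modeled on the standard bound for the theta series of a lattice by those of a sublattice and its quotient, as used in~\cite{RSD}. Evaluating the theta series at a fixed special point, the commutative form of keeping a state fixed, appears in~\cite{BFS}.

\paragraph{Organization.}
Section~\ref{sec:prelim} gives the variational formula and the one-dimensional estimates. Section~\ref{sec:rect} treats rectangular lattices, and Section~\ref{sec:hex} treats general lattices. Section~\ref{sec:end} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\delta>1$ and
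\[
 t=\frac{\pi\delta}2,\qquad t_0=\frac\pi2,\qquad \Delta=t-t_0,\qquad q=e^{-t},\qquad q_0=e^{-t_0}=0.20787\ldots
\]
We write $\theta(x)=\sum_{k\in\Z}e^{-xk^2}$ and $\theta_-(x)=\sum_{k\in\Z}(-1)^ke^{-xk^2}$. Poisson summation gives $\theta(x)=\sqrt{\pi/x}\,\theta(\pi^2/x)$. The function $\theta_-$ is increasing by its product formula, and $\theta_-(x)\le1-2e^{-x}+2e^{-4x}$.

\subsection{Frame bounds as extremal theta series}

Put $\rho(u,\xi)f(x)=e^{2\pi i\xi(x-u/2)}f(x-u)$, so that $\langle\rho(w)g,g\rangle=e^{-\pi|w|^2/2}$. Let $\Lambda=\delta^{-1/2}M\Z^2$ with $\det M=1$, and let $Q(n)=|Mn|^2$. We write $A(Q)$ and $B(Q)$ for the frame bounds, and we use two standard facts.

First, by Janssen's representation~\cite{Jan95,Gro}, $A(Q)$ and $B(Q)$ are the endpoints of the spectrum of the frame operator
\[
 \delta\sum_{n\in\Z^2}e^{-tQ(n)}W(n),\qquad W(n)=\rho(\sqrt\delta\,Mn).
\]
The unitaries $W(n)$ satisfy
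\begin{equation}\label{eq:weyl}
 W(k,l)W(k',l')=e^{\pi i\delta(lk'-kl')}W(k+k',l+l').
\end{equation}
Second, they generate the rotation algebra $\mathcal A_\delta$, the universal $C^*$-algebra for \eqref{eq:weyl}~\cite{Rie}. It does not depend on $M$, and it has a faithful trace with $\tr W(n)=0$ for $n\ne0$.

A \emph{moment function} is a function $m(n)=\omega(W(n))$, where $\omega$ is a state of $\mathcal A_\delta$. It satisfies $m(0)=1$, $|m|\le1$ and $m(-n)=\overline{m(n)}$. Define
\[
 \Theta_m(Q)=\sum_{n\in\Z^2}m(n)e^{-tQ(n)}.
\]
The endpoints of the spectrum are attained by states, so
\begin{equation}\label{eq:var}
 A(Q)=\delta\min_m\Theta_m(Q),\qquad B(Q)=\delta\max_m\Theta_m(Q).
\end{equation}
Each $R\in SL_2(\Z)$ gives an automorphism $W(n)\mapsto W(Rn)$. If a finite subgroup containing $-\mathrm{Id}$ preserves $Q$, then averaging shows that both extrema are attained at real moment functions invariant under that subgroup.

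\begin{lemma}\label{lem:test}
\textup{(a)} For every primitive $v\in\Z^2$, we have $A(Q)\le\delta\,\theta_-(tQ(v))$ and $B(Q)\ge\delta\,\theta(tQ(v))$.

\textup{(b)} Let $p$ be an integer, $\chi$ a character of $\Z^2$, and $Q'$ a positive form of determinant one. Then
\[
 m(k,l)=(-1)^{pkl}\chi(k,l)\,e^{-\frac\pi2|\delta-p|Q'(k,l)}
\]
is a moment function.
\end{lemma}

\begin{proof}
For (a), we may assume $v=(0,1)$. Represent $\mathcal A_\delta$ on $\ell^2(\Z)$ by $W(1,0)e_j=e_{j+1}$ and $W(0,1)e_j=\pm e^{2\pi i\delta j}e_j$. The vector $e_0$ has moments $m(0,l)=(\pm1)^l$ and $m(k,l)=0$ for $k\ne0$.

For (b), write $Q'(n)=|M'n|^2$, where $\det M'=1$ if $\delta\ge p$ and $\det M'=-1$ otherwise. The operators $(-1)^{pkl}\chi(n)\rho(|\delta-p|^{1/2}M'n)$, $n=(k,l)$, satisfy \eqref{eq:weyl}. Evaluate them at $g$.
\end{proof}

\subsection{Second differences in logarithmic length}

For $s>0$, put $z=\cosh s-1$ and $h=\sinh s$, so that $h^2=z^2+2z$. For $T\ge t_0$, define
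\[
 E(T,s)=\tfrac12\bigl(e^{-Te^s}+e^{-Te^{-s}}\bigr)-e^{-T}=e^{-T}\bigl(e^{-Tz}\cosh Th-1\bigr).
\]
Differentiation gives
\begin{equation}\label{eq:Ederiv}
 \partial_sE=Te^{-T\cosh s}\sinh(Th-s),\qquad
 \partial_TE=e^{-T}\bigl(1-e^{-Tz}\cosh(Th-s)\bigr).
\end{equation}
In particular, $E$ is positive and increasing in $s$. When $s\le\log2$, we have $z\le1/4$ and $h\le3/4$. We will then often use $1-e^{-wz}\ge4z(1-e^{-w/4})$ for $w\ge0$.

\begin{lemma}\label{lem:E}
\begin{enumerate}
\item[\textup{(a)}] $E(T,s)\ge\frac{T-1}2e^{-T}(1-e^{-2Tz})$.
\item[\textup{(b)}] If $s\le s_0$ and $Te^{-s_0}\ge3+\sqrt3$, then $E(T,s)\le\frac{z}{2z_0}\exp(-Te^{-s_0})$, where $z_0=\cosh s_0-1$.
\item[\textup{(c)}] If $s\le\log2$ and $T\ge2\pi$, then $-E\le\partial_TE\le-E/3$.
\item[\textup{(d)}] If $s\le\log2$, then $\partial_TE\ge0$ for $T\le t_0+0.4$, and $\partial_TE\ge0.165z$ for $T\le t_0+0.12$.
\end{enumerate}
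\end{lemma}

\begin{proof}
(a) We have $h^{2j}\ge z^{2j}+2jz^{2j-1}$. Comparing power series gives $\cosh Th\ge\cosh Tz+T\sinh Tz$, which is the claim.

(b) Let $\phi(x)=x^2(x-3)e^{-x}$, which decreases for $x\ge3+\sqrt3$. With primes denoting $s$-derivatives,
\[
 (E''\sinh s-E'\cosh s)'=(E'''-E')\sinh s=\tfrac12\bigl(\phi(Te^{-s})-\phi(Te^s)\bigr)\sinh s\ge0 .
\]
Hence $dE/dz=E'/\sinh s$ increases, and $E$ is convex in $z$. It vanishes at $z=0$ and is at most $\frac12\exp(-Te^{-s_0})$ at $z=z_0$.

(c) It suffices to prove the same bounds for $\partial_sE$ and integrate in $s$. By \eqref{eq:Ederiv},
\[
 \partial_T\log\partial_sE=T^{-1}-\cosh s+h\coth(Th-s)\ge-e^{-s}\ge-1.
\]
For the upper bound, note that $Th-s\ge5.28h$ and $x\coth x\le\sqrt{1+x^2}$. If $h\le0.6$, the last two terms sum to at most $\sqrt{h^2+0.036}-\sqrt{h^2+1}<-0.53$. If $h\ge0.6$, they sum to at most $-\frac12+\frac34(\coth3.16-1)<-0.497$. Since $T^{-1}<0.16$, the claim follows.

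(d) Here $s\ge0.92h$ and $h^2/2\le9z/8$. Using $\cosh x\le e^{x^2/2}$ in \eqref{eq:Ederiv}, we get
\[
 \partial_TE\ge e^{-T}(1-e^{-wz}),\qquad w=T-\tfrac98(T-0.92)^2 .
\]
The function $w$ is positive on $[t_0,t_0+0.4]$ and exceeds $1.02$ on $[t_0,t_0+0.12]$. Finally, $4e^{-t_0-0.12}(1-e^{-0.255})>0.165$.
\end{proof}

Let $y=e^s$ and $Q_y(k,l)=yk^2+l^2/y$. The set $I=\{(k,l):k\ge1,\ l\ge0\}$ meets each nonzero orbit of the quarter turn $(k,l)\mapsto(-l,k)$ exactly once. If $m$ is invariant under the quarter turn, then
\begin{equation}\label{eq:change}
 \Theta_m(Q_y)-\Theta_m(Q_1)=4\sum_{I}m(k,l)D_{kl},\qquad
 D_{kl}=\tfrac12\bigl(e^{-tQ_y(k,l)}+e^{-tQ_y(l,k)}\bigr)-e^{-t(k^2+l^2)} .
\end{equation}
The three main terms are
\[
 a=D_{10}=E(t,s),\qquad b=-D_{11}=q^2(1-e^{-2tz}),\qquad c=D_{20}=E(4t,s).
\]
Let $J=I\setminus\{(1,0),(1,1),(2,0)\}$. For $(k,l)\in J$, define
\[
 d_{kl}=\begin{cases}2e^{-\pi k^2/4},&l=0,\\ \frac\pi2kl\,e^{-\pi kl},&l\ge1,\ l\ne k,\\ \pi k^2e^{-\pi k^2},&l=k,\end{cases}
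 \qquad
 r_{kl}=\begin{cases}k^2,&l=0,\\ 4kl-\frac83,&l\ge1.\end{cases}
\]

\begin{lemma}\label{lem:tail}
For $s\le\log2$, $t\ge t_0$ and $(k,l)\in J$,
\[
 |D_{kl}|\le d_{kl}e^{-3\Delta}z,\qquad \bigl|(\partial_t+\tfrac43)D_{kl}\bigr|\le r_{kl}d_{kl}e^{-3\Delta}z .
\]
Moreover,
\begin{gather*}
 \sum_Jd_{kl}<0.0144,\qquad \sum_{J,\,l\ge1}d_{kl}<0.0126,\qquad \sum_{k,l\ge2}d_{kl}<10^{-4},\\
 \sum_J(k+l)^2d_{kl}<0.136,\qquad \sum_Jr_{kl}d_{kl}<0.087 .
\end{gather*}
\end{lemma}

\begin{proof}
For $l=0$, apply Lemma~\ref{lem:E}(b) and (c) with $T=k^2t$ and $s_0=\log2$.

For $l\ge1$, put $X(u)=t(k^2e^u+l^2e^{-u})$ and $X_*=2tkl\ge2\pi$. Then $X''=X$ and $X'^2=X^2-X_*^2$. Write $x=X-X_*\ge0$. For any smooth $F$,
\[
 \tfrac12\bigl(F(s)+F(-s)\bigr)-F(0)=\int_0^s(s-u)\,\frac{F''(u)+F''(-u)}2\,du,
\]
and the weight $s-u$ has total mass $s^2/2\le z$.

Take first $F=e^{-X}$. Then $e^{X_*}F''=\bigl((2x-1)X_*+x^2-x\bigr)e^{-x}$. This is at least $-X_*$ and at most $0.447X_*+0.31\le X_*/2$. If $k\ne l$, then $x\ge t>1$ at one of the points $\pm u$, and $F''\ge0$ there. Hence $|D_{kl}|\le zX_*e^{-X_*}$, with an extra factor $\frac12$ when $k\ne l$.

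Next take $F=(X-4t/3)e^{-X}=-t(\partial_t+\frac43)e^{-X}$, and put $Y=X_*-4t/3-2>2$. Then
\[
 e^{X_*}F''=x(2X_*+x)(Y+x)e^{-x}-(X_*+x)(Y+1+x)e^{-x}.
\]
The first term is at most $0.74X_*Y+0.55(2X_*+Y)+1.35\le X_*(Y+2)$. The second decreases in $x$, so it is at most $X_*(Y+1)$. Both are nonnegative, and therefore $|(\partial_t+\frac43)D_{kl}|\le z(2kl-\frac43)X_*e^{-X_*}$. The two bounds follow from $X_*e^{-X_*}\le\pi kl\,e^{-\pi kl}e^{-3\Delta}$.

For the sums, rounded up, $d_{21}=d_{12}=5.8668\cdot10^{-3}$, $d_{30}=1.7029\cdot10^{-3}$, $d_{31}=d_{13}=3.803\cdot10^{-4}$, $d_{22}=4.39\cdot10^{-5}$ and $d_{41}=d_{14}=2.2\cdot10^{-5}$. All other indices contribute less than $10^{-5}$ to the unweighted sums and less than $3\cdot10^{-4}$ to the weighted ones.
\end{proof}

\section{Rectangular Lattices at Every Density}\label{sec:rect}

Let $A(y)$ and $B(y)$ be the frame bounds of the lattice $\sqrt{y/\delta}\,\Z\times(y\delta)^{-1/2}\Z$, whose form is $Q_y$. A quarter turn shows that both are unchanged under $y\mapsto1/y$.

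\begin{theorem}[The square lattice]\label{thm:square}
For every $\delta>1$ and every $y\ne1$,
\[
 A(y)<A(1)\qquad\text{and}\qquad B(y)>B(1).
\]
\end{theorem}

We assume $y>1$ and prove the two inequalities separately.

\subsection{Positive theta mixtures and the upper bound}

The next lemma says that, for a suitable maximizer $m$, the series $\Theta_m(Q_y)$ is a positive mixture of the theta functions $\sum_le^{-tl^2/y}\zeta^l$, $|\zeta|=1$.

\begin{lemma}\label{lem:mixture}
There is a real maximizer $m$ of $\Theta_m(Q_1)$, invariant under the quarter turn, with the following property. For each $k$ there is a positive measure $\kappa_k$ on the unit circle such that $m(k,l)=\int\zeta^l\,d\kappa_k(\zeta)$ for all $l$. In particular, $|m(k,l)|\le m(k,0)$.
\end{lemma}

\begin{proof}
Let $K=\sum_ne^{-tQ_1(n)}W(n)$, a positive operator, and define states $\omega_j=\tr(K^j\,\cdot\,)/\tr K^j$. They are invariant under the quarter turn. Since the trace is faithful, $\omega_j(K)\to\|K\|$. Every weak limit point therefore gives an invariant maximizer.

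Put $U=W(1,0)$ and $V=W(0,1)$. Then $W(k,l)=e^{-\pi i\delta kl}V^lU^k$, so
\[
 K=\sum_kf_k(V)U^k,\qquad f_k(\zeta)=e^{-tk^2}\sum_le^{-tl^2}(e^{-\pi i\delta k}\zeta)^l .
\]
Poisson summation shows that $f_k>0$. Conjugation by $U$ rotates the argument of a function of $V$, so $K^j=\sum_kF_k(V)U^k$ with all $F_k\ge0$. The numbers $\tr(W(k,l)K^j)$, $l\in\Z$, are the Fourier coefficients of a rotation of $F_{-k}$. Thus $l\mapsto\omega_j(W(k,l))$ is positive definite, and this property passes to the limit.
\end{proof}

Large aspect ratios are handled by a majorization inequality. The two pairs in it have the same product, and the pair on the left is the more balanced one.

\begin{proposition}\label{prop:major}
For all $y,y'>0$, with $y''=yy'/(y+y')$,
\[
 B(y)B(y')\le B(y+y')B(y'').
\]
\end{proposition}

\begin{proof}
Let $\alpha=\delta^{-1/2}$ and $g_y(x)=(2y)^{1/4}e^{-\pi yx^2}$. The Ron--Shen formula~\cite{RS,Gro}, after a dilation, states that
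\[
 B(y)=\alpha^{-1}\sup_x\|P_y(x)\|^2,\qquad P_y(x)=\bigl(g_y(x+\alpha k-j/\alpha)\bigr)_{j,k\in\Z}.
\]
In $P_y(x_1)\otimes P_{y'}(x_1+x_2)$, replace the indices $j_2,k_2$ by $j_1+j_2,\,k_1+k_2$. With $w_i=x_i+\alpha k_i-j_i/\alpha$, the entries become
\[
 g_y(w_1)g_{y'}(w_1+w_2)=g_{y+y'}(w_1+\gamma w_2)\,g_{y''}(w_2),\qquad \gamma=\frac{y'}{y+y'} .
\]
The block indexed by $(j_2,k_2)$ is the positive number $g_{y''}(w_2)$ times $P_{y+y'}(x_1+\gamma w_2)$. The norm of a block matrix is at most the norm of its matrix of block norms. Hence
\[
 \|P_y(x_1)\|\,\|P_{y'}(x_1+x_2)\|\le\|P_{y''}(x_2)\|\,\sup_x\|P_{y+y'}(x)\| .
\]
Take the supremum over $x_1$ and $x_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}: the upper bound]
First let $y\le2$, and take $m$ from Lemma~\ref{lem:mixture}. By Lemma~\ref{lem:test}(a),
\[
 1+2q\le B(1)/\delta\le1+4q\bigl(m(1,0)+q+q^3+2q^4+\cdots\bigr),
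\]
so $m(1,0)\ge1/4$. In \eqref{eq:change}, the terms with $l=0$ are nonnegative. Those with $\min(k,l)=1$ have $|m(k,l)|\le m(1,0)$, by the lemma and invariance. Lemma~\ref{lem:E}(a) gives
\[
 a-b\ge4z(1-e^{-t/2})\Bigl(\frac{t-1}2-q\Bigr)q\ge0.035\,e^{-\Delta}z .
\]
Lemma~\ref{lem:tail} now yields
\[
 \frac{B(y)-B(1)}{4\delta}\ge\Bigl(\tfrac14(0.035-0.0126)-10^{-4}\Bigr)e^{-\Delta}z>0 .
\]

If $y>2$, write $y=y_1+1/y_1$ with $1<y_1<y$. Proposition~\ref{prop:major} applied to $(y_1,1/y_1)$ gives $B(y_1)\le B(y)$. Each such step lowers the aspect ratio by at least $1/y$, so finitely many steps lead into $(1,2]$.
\end{proof}

\subsection{Moments of a minimizing state}

Fix a real minimizer $m$ of $\Theta_m(Q_1)$ that is invariant under the quarter turn. The sign $\sigma_{kl}=(-1)^{kl+k+l}$ equals $+1$ exactly when $k$ and $l$ are both even. Put
\[
 \mu_{kl}=\sigma_{kl}m(k,l),\qquad \nu_{kl}=1-\mu_{kl}\in[0,2],\qquad \mu=\mu_{10},\qquad \nu=\nu_{10}.
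\]
The unitaries $\widetilde W(k,l)=\sigma_{kl}W(k,l)$ satisfy \eqref{eq:weyl} with $\delta$ replaced by $\delta-1$. Note that $\pi(\delta-1)=2\Delta$.

Define $G(x,y)=\sum_{k,l}\sigma_{kl}e^{-xQ_y(k,l)}=2\theta(4xy)\theta(4x/y)-\theta(xy)\theta(x/y)$. With $Y=\pi y/2$, Poisson summation in $l$ gives
\begin{equation}\label{eq:G}
 G(t_0w,y)=\sqrt{2y/w}\,\bigl[\theta(Y/w)\theta(4Yw)-\theta(Yw)\theta(4Y/w)\bigr].
\end{equation}
In particular, $G(t_0,y)=0$ for every $y$. This cancellation is what permits a comparison near the critical density.

We also need the function $\psi(x)=\sin x/(2+2\sin x)$, which is concave on $[0,\pi]$, and the abbreviation $\Delta_*=\min(\Delta,0.12)$.

\begin{lemma}\label{lem:moments}
\begin{enumerate}
\item[\textup{(a)}] For $(k,l)\in I$, we have $\nu_{kl}\le(k+l)^2\nu$ if $kl$ is even, and $\nu_{kl}\cos2\Delta\le(k+l)^2\nu$ if $kl$ is odd.
\item[\textup{(b)}] If $\Delta\le\pi/4$, then $\nu\ge\psi(2\Delta)$ and $\nu_{11}\ge\psi(4\Delta)$.
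\item[\textup{(c)}] $\mu\ge0.79e^{-\Delta}$.
\item[\textup{(d)}] If $\Delta\le0.4$, then $\nu_{11}\ge1.3\Delta_*$, $\nu\le1.26\Delta$ and $\mu\ge e^{-4\Delta/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega$ be the state with moments $m$, and let $\|X\|_\omega=\omega(X^*X)^{1/2}$.

(a) For unitaries, $\|1-X\|_\omega^2=2-2\operatorname{Re}\omega(X)$ and $\|1-XX'\|_\omega\le\|1-X\|_\omega+\|1-X'\|_\omega$. Also $\widetilde W(v)\widetilde W(n)\widetilde W(v)=\widetilde W(n+2v)$. So if $kl$ is even, $\widetilde W(k,l)$ is a product of $k+l$ factors equal to $\widetilde W(1,0)$ or $\widetilde W(0,1)$. If $kl$ is odd, the same holds up to a phase $e^{\pm2i\Delta}$. The triangle inequality gives $1-\mu_{kl}\le(k+l)^2\nu$ in the first case and $1-\mu_{kl}\cos2\Delta\le(k+l)^2\nu$ in the second. Both claims follow.

(b) Let $n'$ be the quarter turn of $n$. Then
\[
 \omega\bigl((1-\widetilde W(n))^*(1-\widetilde W(n'))\bigr)=2\nu_n-1+e^{\pm2i\Delta|n|^2}\mu_{n'-n}.
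\]
By Cauchy--Schwarz, the modulus is at most $2\nu_n$. Since $\mu_{n'-n}$ is real, the modulus is at least $|2\nu_n-1|\,|\sin(2\Delta|n|^2)|$. Take $n=(1,0)$ and $n=(1,1)$.

(c) Write $N=k^2+l^2$. We have $A(1)/\delta=G(t,1)-4\sum_I\sigma_{kl}q^N\nu_{kl}$. By (a), the indices with $\sigma_{kl}=1$ contribute at most $4.04q^4\nu$ to the sum. Hence
\begin{equation}\label{eq:Alower}
 A(1)/\delta\ge G(t,1)+4q\bigl[(1-4.04q^3)\nu+q\nu_{11}\bigr].
\end{equation}
On the other hand, $\sigma_{kl}e^{-\Delta N}$ is a moment function by Lemma~\ref{lem:test}(b). So
\[
 A(1)/\delta\le G(t,1)-4\sum_I\sigma_{kl}q^N(1-e^{-\Delta N})\le G(t,1)+4q\bigl[1-e^{-\Delta}+q(1-e^{-2\Delta})\bigr].
\]
In the last step, the term $(2,0)$ absorbs all terms with $N\ge5$, because $1-e^{-\Delta N}\le\frac N4(1-e^{-4\Delta})$ and $\sum_{I,\,N\ge5}\frac N4q^{N-4}<1$. Comparing the two bounds gives
\begin{equation}\label{eq:energy}
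 \nu\le1-e^{-\Delta}+q(1-e^{-2\Delta}-\nu_{11})+4.04q^3\nu .
\end{equation}
Since $\nu\le2$ and $8.08q^2\le e^{-2\Delta}$, we obtain $\mu\ge e^{-\Delta}-q=(1-q_0)e^{-\Delta}$.

(d) The first bound follows from (b), concavity, and $\psi(0.48)>0.156$. It implies
\[
 1-e^{-2\Delta}-\Delta\le\min(\Delta,0.154)\le\nu_{11},
\]
so the bracket multiplying $q$ in \eqref{eq:energy} is at most $\Delta$. Thus $\nu\le(1+q_0)\Delta/(1-4.04q_0^3)\le1.26\Delta$. Substituting this back into \eqref{eq:energy} gives $\mu e^\Delta\ge1-0.26\Delta\ge e^{-\Delta/3}$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:square}: the lower bound]
For $y\le2$, we use the minimizer fixed above. By \eqref{eq:var} and \eqref{eq:change},
\begin{equation}\label{eq:H}
 \frac{A(y)-A(1)}{4\delta}\le H:=-\mu a+\mu_{11}b+\mu_{20}c+R,\qquad R=\sum_J\sigma_{kl}\mu_{kl}D_{kl}.
\end{equation}

\emph{Case 1: $y\le2$ and $\Delta\le0.4$.}
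A superscript $0$ denotes the value at $t=t_0$, with $s$ unchanged. Put $R^0=\sum_J\sigma_{kl}D^0_{kl}$. The identity $G(t_0,y)=G(t_0,1)$ reads
\begin{equation}\label{eq:critical}
 -a^0+b^0+c^0+R^0=0 .
\end{equation}
Let $\lambda=e^{-4\Delta/3}$. Since $\partial_t\log b\le-2+1/t<-4/3$, we have $b\le\lambda b^0$. Lemma~\ref{lem:E}(c) gives $c\le\lambda c^0$, and Lemma~\ref{lem:E}(d) gives $a\ge a^0+0.165\Delta_*z$. By Lemma~\ref{lem:moments}(d), $\mu\ge\lambda$ and $\mu_{11}\le1-1.3\Delta_*$. Finally, $b^0\ge4ze^{-\pi}(1-e^{-\pi/4})\ge0.094z$. Insert these bounds in \eqref{eq:H} and use \eqref{eq:critical}:
\[
 H/\lambda\le-0.165\Delta_*z-1.3\Delta_*b^0+(R/\lambda-R^0)\le-0.287\Delta_*z+|R/\lambda-R^0| .
\]
If $\Delta\ge0.12$, Lemma~\ref{lem:tail} bounds the last term by $0.0288z$, which is less than $0.287\cdot0.12z$. If $\Delta\le0.12$, then $\cos2\Delta>0.97$, and Lemmas~\ref{lem:tail} and~\ref{lem:moments} give
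\[
 |R/\lambda-R^0|\le\sum_J\Bigl(\nu_{kl}\frac{|D_{kl}|}\lambda+\Bigl|\frac{D_{kl}}\lambda-D^0_{kl}\Bigr|\Bigr)
 \le\Bigl(\frac{0.136\cdot1.26}{0.97}+0.087\Bigr)\Delta z<0.27\Delta z .
\]
In both ranges, $H<0$.

\emph{Case 2: $y\le2$ and $\Delta\ge0.4$.}
We compare each term with $a$. By Lemma~\ref{lem:E}(a),
\[
 b/a\le\frac{2q}{t-1}\le0.429e^{-\Delta},\qquad a\ge2(t-1)(1-e^{-t/2})qz\ge0.252e^{-\Delta}z .
\]
The second bound and Lemma~\ref{lem:tail} give $|R|/a\le0.039e^{-\Delta}$.

The numbers $e^{-ty}$ and $e^{-t/y}$ have mean $\bar q=q+a$ and product $P=q^2-b$. Therefore
\[
 c=8\bar q^4-8\bar q^2P+P^2-q^4\le8\bar q^2\bigl((\bar q+q)a+b\bigr).
\]
Since $a$ increases with $y$, we have $\bar q\le\frac12(e^{-t/2}+e^{-2t})$. It follows that $8\bar q^2\le0.461e^{-\Delta}$ and $\bar q+q+b/a\le0.623$, so $c/a\le0.288e^{-\Delta}$. By Lemma~\ref{lem:moments}(c),
\[
 H/a\le(-0.79+0.429+0.288+0.039)e^{-\Delta}<0 .
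\]

\emph{Case 3: $y\ge2$ and $\Delta\le0.27$.}
Put $w=2\delta-1<1.35$, so that $t+\Delta=t_0w$. Lemma~\ref{lem:test}(b) with $p=1$ and $Q'=Q_y$, followed by \eqref{eq:G}, gives
\[
 A(y)/\delta\le G(t_0w,y)\le\theta(4Y/w)\,\sqrt{2y/w}\,\bigl[\theta(Y/w)-\theta(Yw)\bigr],\qquad Y=\pi y/2\ge\pi .
\]
The right side decreases in $Y$, because
\[
 \sqrt Y\bigl[\theta(Y/w)-\theta(Yw)\bigr]=\sum_{k\ne0}\int_{1/w}^wk^2Y^{3/2}e^{-k^2Yx}\,dx
\]
and $Y/w>3/2$. At $Y=\pi$ we use $\theta(\pi/w)=\sqrt w\,\theta(\pi w)$ and $1-w^{-1/2}\le\delta-1$. This gives
\[
 A(y)/\delta\le2\,\theta(9)\,\theta(\pi)\,(\delta-1)<1.39\Delta .
\]
For the square, we have $G(t_0,1)=0$ and $\partial_tG(t,1)\ge4q+8q^2-16q^4-32q^8-\cdots\ge4q+7q^2$. By integration and concavity,
\[
 G(t,1)\ge4q_0(1-e^{-\Delta})+3.5q_0^2(1-e^{-2\Delta})\ge0.96\Delta .
\]
In this range $q\ge0.158$, and Lemma~\ref{lem:moments}(b) with concavity gives $\nu\ge0.628\Delta$ and $\nu_{11}\ge0.86\Delta$. Hence \eqref{eq:Alower} yields $A(1)/\delta\ge(0.96+0.38+0.08)\Delta>1.39\Delta$.

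\emph{Case 4: $y\ge2$ and $\Delta\ge0.27$.}
Now $v=e^{-t/2}<0.4$. By Lemma~\ref{lem:test}(a), $A(y)/\delta\le\theta_-(t/2)\le1-2v+2v^4$. Since $|m|\le1$, we also have $A(1)/\delta\ge2-\theta(t)^2\ge1-4v^2-4.15v^4$. The second bound exceeds the first by $2v(1-2v-3.075v^3)>0$.
\end{proof}

\section{The Hexagonal Lattice at Density at Least Two}\label{sec:hex}

Let $N(k,l)=k^2+kl+l^2$. The hexagonal lattice has the form $Q_*=\frac2{\sqrt3}N$.

\begin{theorem}[The hexagonal lattice]\label{thm:hex}
Let $\delta\ge2$. If a lattice of density $\delta$ with form $Q$ is not hexagonal, then
\[
 A(Q)<A(Q_*)\qquad\text{and}\qquad B(Q)>B(Q_*).
\]
\end{theorem}

Put $T=\pi\delta/\sqrt3$, so that $tQ_*=TN$. Let $T_0=2\pi/\sqrt3=3.62759\ldots$ and $\eta=T-T_0\ge0$. The rotation $(k,l)\mapsto(-l,k+l)$ preserves $N$ and splits $\Z^2\setminus\{0\}$ into orbits of size six. There is one orbit with $N=1$, the \emph{first shell}, and one each with $N=3$ and $N=4$. Every other orbit has $N\ge7$, and each value of $N$ is taken by at most $N$ orbits. Consequently,
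\begin{equation}\label{eq:orbits}
 \sum_{O:\,N\ge3}e^{-TN}\le1.03e^{-3T},\qquad
 \frac13\sum_{O:\,N\ge3}e^{-(0.55N-1)T}\le0.036e^{-0.65\eta},
\end{equation}
where the sums run over orbits. In the second sum at $T=T_0$, the orbits with $N=3$, $N=4$ and $N\ge7$ contribute at most $0.0947$, $0.0129$ and $0.0003$.

\subsection{Convexity along an orbit}

Suppose that $Q$ has eigenvalues $e^{\pm s}$ relative to $Q_*$, and define $z$ and $h$ as before. On an orbit with $N=N_O$, the mean of $e^{-tQ}-e^{-tQ_*}$ is $f(TN_O,\varphi_O)$ for some angle $\varphi_O$, where
\[
 f(X,\varphi)=\frac13\sum_{j=0}^2\exp\bigl(-X(\cosh s+hv_j)\bigr)-e^{-X},\qquad v_j=\cos(\varphi+2\pi j/3).
\]
Let $s_0=\log(20/11)$, so that $e^{-s_0}=0.55$ and $z_0=\cosh s_0-1=0.18409\ldots$.

\begin{lemma}\label{lem:orbit}
Let $0<s\le s_0$. For every $\varphi$,
\begin{align*}
 f(X,\varphi)&\ge\frac z{z_0}\,e^{-X}\bigl(0.092+0.118(X-T_0)\bigr)&&\text{if }X\ge T_0,\\
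 f(X,\varphi)&\le\frac z{3z_0}\,e^{-0.55X}&&\text{if }X\ge3T_0 .
\end{align*}
\end{lemma}

\begin{proof}
The $v_j$ are the roots of $4v^3-3v=\cos3\varphi$. The derivative of $\sum_jF(v_j)$ with respect to $\cos3\varphi$ is one quarter of the second divided difference of $F'$ at these roots. It is negative for $F(v)=e^{-xv}$ with $x>0$. The extreme cases $\cos3\varphi=\pm1$ therefore give
\[
 e^{-x}+2e^{x/2}\le\sum_je^{-xv_j}\le e^x+2e^{-x/2}\le2\cosh x+1 .
\]
The last bound implies $f\le\frac23E(X,s)$. Since $0.55\cdot3T_0>3+\sqrt3$, Lemma~\ref{lem:E}(b) proves the second assertion.

For the first, put $L(x)=\log\frac13(e^{-x}+2e^{x/2})$ and $\Gamma(X,z)=L(Xh)-Xz$. Then $f\ge e^{-X}(e^\Gamma-1)\ge e^{-X}\Gamma$. We claim that $\Gamma$ is concave in $z$. We have $\partial_z\Gamma=XL'(Xh)\coth s-X$, and this decreases in $s$ provided that $xL''(x)/L'(x)\le1/(1+h^2)$ at $x=Xh$. With $u=3x/2$,
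\[
 \frac{xL''(x)}{L'(x)}=\frac{3u}{2e^u-1-e^{-u}}\le\frac1{1+u^2/6},\qquad \frac{u^2}6=\frac38X^2h^2\ge h^2 .
\]
This proves the claim, and so $\Gamma(X,z)\ge(z/z_0)\Gamma(X,z_0)$. Finally, $\Gamma$ is convex in $X$. At $(T_0,z_0)$ its value is $0.0925\ldots$ and its $X$-derivative is at least $0.118$.
\end{proof}

\subsection{Comparison with the hexagonal state}

\begin{proof}[Proof of Theorem~\ref{thm:hex}]
Choose a lattice basis whose first vector is shortest. We may then write $Q(k,l)=|k+l\tau|^2/y$, where $0\le\operatorname{Re}\tau\le1$ and $y=\operatorname{Im}\tau\ge\sqrt3/2$. The form $Q_*$ corresponds to $\tau_*=\frac12+\frac{\sqrt3}2i$.

\emph{Elongated lattices.}
Suppose that $y\ge5/4$, so $Q(1,0)\le0.8$. By Lemma~\ref{lem:test}(a), both $B(Q)/\delta-1$ and $1-A(Q)/\delta$ are at least $2e^{-0.8t}(1-e^{-2.4t})$. Since $t\ge\pi$, this exceeds $6.09e^{-T}$. By \eqref{eq:orbits}, every moment function satisfies $|\Theta_m(Q_*)-1|\le6.005e^{-T}$. Both inequalities follow.

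\emph{The first-shell moment.}
Let $\varepsilon=+1$ for the upper bound and $\varepsilon=-1$ for the lower bound. Choose a real, rotation-invariant moment function $m$ maximizing $\varepsilon\Theta_m(Q_*)$, and let $m_1$ be its value on the first shell.

Apply Lemma~\ref{lem:test}(b) with $Q'=Q_*$, with $p$ a nearest integer to $\delta$, and with $\chi(k,l)=e^{i\beta(k-l)}$. The resulting moment function has mean
\[
 \tfrac13\bigl(2\cos\beta+(-1)^p\cos2\beta\bigr)\,e^{-\pi|\delta-p|/\sqrt3}
\]
on the first shell. The prefactor takes the values $1$ and $-\frac12$ when $p$ is even, and $-1$ and $\frac12$ when $p$ is odd. Also $\pi|\delta-p|/\sqrt3\le\eta_*:=\min(\eta,0.907)$. Comparing with $m$ and using \eqref{eq:orbits}, we obtain
\begin{equation}\label{eq:m1}
 \varepsilon m_1\ge\tfrac12e^{-\eta_*}-2.06e^{-2T}\ge0.498e^{-\eta_*}.
\end{equation}

\emph{The remaining lattices.}
Suppose that $y\le5/4$. The parameter $s$ is the hyperbolic distance from $\tau$ to $\tau_*$, so
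\[
 \cosh s=1+\frac{|\tau-\tau_*|^2}{\sqrt3\,y}\le\frac{y+1/y}{\sqrt3}\le\frac{2.05}{\sqrt3}<\cosh s_0 .
\]
Since the lattice is not hexagonal, $s>0$. Lemma~\ref{lem:orbit} shows that $f$ is positive on every orbit. Together with \eqref{eq:orbits} and \eqref{eq:m1}, it gives
\[
 \frac\varepsilon6\bigl(\Theta_m(Q)-\Theta_m(Q_*)\bigr)
 \ge\frac z{z_0}e^{-T}\Bigl[0.498e^{-\eta_*}(0.092+0.118\eta)-0.036e^{-0.65\eta}\Bigr].
\]
For $\eta\le0.907$, the bracket is at least $e^{-\eta}\bigl(0.045(1+\eta)-0.036e^{0.35\eta}\bigr)>0$. For larger $\eta$ it is increasing. The theorem now follows from \eqref{eq:var}.
\end{proof}

\section{Concluding Remarks}\label{sec:end}

\paragraph{General lattices below density two.}
For $1<\delta<2$, the hexagonal conjecture is not proved here. The obstacle is more than a loss in the constants. As $s\to0$,
\[
 f(T,\varphi)=\tfrac14T(T-2)e^{-T}s^2+O(s^3).
\]
So the first shell has the wrong convexity when $\delta<2\sqrt3/\pi$. A proof near the critical density would have to use precise information on the higher shells, or let the test state vary with the lattice.

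\paragraph{Convexity at all aspect ratios.}
Taking $y'=y$ in Proposition~\ref{prop:major} gives $B(y)^2\le B(2y)B(y/2)$. It is natural to ask whether $\log B(e^s)$ is convex and $\log A(e^s)$ is concave on all of $\R$, at every density. Karamata's inequality would then order the frame bounds of separable systems of this density per coordinate in $L^2(\R^d)$ by logarithmic majorization, as it orders spanning-tree counts in~\cite{Zhang}. Theorem~\ref{thm:square} identifies the extremal point but does not give monotonicity away from it.

\end{document}
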